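\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{Question}[teo]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\vol}{vol}

\title[Unbounded volumes on a fixed manifold]{Unbounded volumes of varieties of general type on a fixed differentiable manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many simply connected smooth projective varieties of general type, of dimension $10$, which are diffeomorphic to each other and whose canonical volumes tend to infinity.

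Hence, in every dimension $n\geq 10$, the varieties of general type with a given underlying differentiable manifold can form infinitely many deformation classes, and need not even be birationally bounded. In dimension at most three the volume is known to be bounded by the Betti numbers.

The examples are obtained from a double and a triple covering, by moving one of the two branch divisors with an automorphism of infinite order.
\end{abstract}
\maketitle

\section*{Introduction}

In 1977 D. Gieseker proved in \cite{gieseker} that the surfaces of general type with given Chern numbers have a quasi-projective moduli space. It follows that a closed $4$-manifold carries only finitely many deformation classes of complex structures of general type, although by \cite{manetti} their number can be arbitrarily large.

For a smooth complex projective variety $X$ of dimension $n$, the relevant invariant is the volume
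$$\vol(X):=\limsup_{r\to\infty}\ \frac{h^0(X,rK_X)}{r^n/n!}.$$
It is positive exactly when $X$ is of general type, and a set of $n$-folds of general type is birationally bounded if and only if their volumes are bounded (\cite{h-m}, \cite{takayama}). The finiteness problem in higher dimension is therefore the following: {\em is the volume bounded in terms of the underlying differentiable manifold?}

Cascini and Tasin \cite{c-t} showed that the answer is positive for threefolds. It is also positive, in any dimension, if $b_2=1$ (Koll\'ar, \cite[Theorem 4.2.3]{flips}). Our main result is that in general it is negative.

\begin{teo}\label{main}
There is an infinite sequence of simply connected smooth projective varieties of general type and of dimension $10$, all diffeomorphic to each other, whose volumes tend to infinity.
\end{teo}

\begin{cor}\label{alldim}
For each $n\geq 10$ there is a closed differentiable manifold of real dimension $2n$ carrying projective structures of general type of arbitrarily large volume. They are not birationally bounded, and they form infinitely many classes under deformation in smooth projective families.
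\end{cor}

Schreieder and Tasin \cite{s-t}, answering a question of Kotschick \cite{kotschick}, had shown that from dimension four on most Chern numbers are not bounded by the differentiable manifold. Their varieties are projective bundles, so they have volume zero.

Our method is to produce multiple fibres which contribute to the canonical divisor, but which homology sees at a single prime. We take a family over an abelian surface with double fibres along one curve and triple fibres along another. The volume grows with the number of intersection points of the two curves. On the other hand, homology localized at any given prime sees at most one of the curves. So we can move the first curve by an automorphism, keep the second one fixed, and leave the size of the integral homology bounded. After a finite quotient, which kills the fundamental group, a theorem of Sullivan \cite{sullivan} leaves only finitely many possibilities for the diffeomorphism type.

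Several ingredients have predecessors. Our fibres come from quotients of products of curves, of general type and with $\chi(\hol)=0$; varieties of this kind go back to Ein and Lazarsfeld \cite{e-l} and to Chen, Debarre and Jiang \cite{cdj}. Singular fibres which are invisible in homology are the subject of \cite{c-k} and \cite{cksw}. Twisting one factor of a product by an automorphism is used for surfaces in \cite{bcg}, and treating two primes independently is the principle of Zabrodsky's mixing of homotopy types \cite{zabrodsky}.

In the first section we construct the fibres. In the second we define a sequence of varieties $X_k$ and calculate their volumes, and in the third we show that they are simply connected. The fourth section compares their cohomology rings and Pontryagin classes. The last one concludes the proofs and states the cases which we leave open.

\section{Two fourfolds with a homologically trivial \'etale covering}\label{fourfolds}

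We shall repeatedly use the following known results.

\begin{enumerate}
\item[(A)] If a group $G$ acts properly discontinuously on a simply connected manifold $M$, then $\pi_1(M/G)$ is the quotient of $G$ by the subgroup generated by the elements having a fixed point (\cite{armstrong}). Resolving quotient singularities does not change the fundamental group (\cite[Theorem 7.8]{shaf}).
\item[(B)] The {\em age} of an automorphism of finite order at a fixed point is $\sum a_j$, where $e^{2\pi i a_j}$, $0\leq a_j<1$, are its eigenvalues on the tangent space. Let a finite group $G$ act on a smooth projective $n$-fold $V$ with $K_V$ ample, and assume that each $g\neq 1$ has age $\geq 1$ at each of its fixed points. Then the action is free in codimension one and $V/G$ has canonical singularities (the Reid--Tai criterion, see \cite{reid}). Hence a resolution of $V/G$ has volume $K_V^n/|G|$.
\end{enumerate}

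Set $\om:=e^{2\pi i/3}$ and $E:=\C/\Z[\om]$, and denote by $\mu_n$ the group of $n$-th roots of unity. Fix in this section $m\in\{2,3\}$ and a generator $\zeta$ of $\mu_m$. The group $\mu_m$ acts on $E$ and on $E^4$ by scalar multiplication.

Choose a surjective homomorphism $\theta_0\colon \Z[\om]\ra\mu_m$ which is trivial on $(1-\zeta)\Z[\om]$, and define
$$\theta\colon \pi_1(E^4)=\Z[\om]^4\ra\mu_m,\qquad \theta(\la_1,\dots,\la_4):=\prod_i\theta_0(\la_i).$$

For $n\geq 2$, take a cyclic covering $w^n=f$ of $E/\mu_m\cong\PP^1$, where the polynomial $f$ has degree $n$ and has $n$ distinct roots, none of them a critical value of $E\ra\PP^1$. Let $C_n\ra E$ be its pull back. Then $C_n$ is a smooth connected curve of genus at least $2$, and the action of $\mu_m$ lifts to it, commuting with the covering group $\mu_n$. All ramification points are totally ramified, and there $\mu_n$ acts on the local coordinate $w$ by multiplication. Over the fixed points of $\mu_m$ in $E$ the covering is \'etale, and all points above them are fixed by $\mu_m$.

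\begin{df}
We define a product of curves $W_m$, and a subgroup $H_m=\langle h,t\rangle$ of the Galois group of $W_m\ra E^4$, as follows:
$$
\begin{array}{lll}
W_3:=C_3\times C_3\times C_3\times C_3, & h:=(\om,\om,\om,1), & t:=(1,\om,\om^2,\om),\\[2pt]
W_2:=C_2\times C_4\times C_4\times C_2, & h:=(-1,i,i,1), & t:=(-1,-1,1,-1).
\end{array}
$$
Thus $H_3\cong(\Z/3)^2$ and $H_2\cong\Z/4\times\Z/2$.
\end{df}

\begin{lem}\label{code}
\
\begin{enumerate}
\item If a character $(\psi_1,\dots,\psi_4)$ of the Galois group of $W_m\ra E^4$ is trivial on $H_m$, then some $\psi_i$ is trivial.
\item Each nontrivial element of $H_m\times\mu_m$ has age $\geq 1$ at each of its fixed points in $W_m$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Write the character as a vector of exponents $(a,b,c,d)$ and assume that all of them are nonzero.

For $m=3$ we have $a+b+c\equiv b+2c+d\equiv 0 \pmod 3$. The first congruence forces $a\equiv b\equiv c$, and then the second gives $d\equiv 0$.

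For $m=2$ the exponents $a,d$ are odd. Triviality on $t$ shows that $b$ is even, so $b\equiv 2\pmod 4$. Triviality on $h$ reads $2a+b+c\equiv 0\pmod 4$, whence $c\equiv 0 \pmod 4$.

2) Each nontrivial element of $H_3$ has three entries different from $1$. In $H_2$, the element $h^2$ has two entries $-1$, while each other nontrivial element has three entries different from $1$, at least one of them equal to $-1$. In all these cases the age is at least $1$.

If the component in $\mu_m$ is nontrivial, a fixed point lies over a fixed point of $\mu_m$ in $E^4$. There $W_m\ra E^4$ is \'etale, so the age is at least $4/m$.
\end{proof}

\begin{prop}\label{Y}
There is a $\mu_m$-equivariant projective resolution $Y_m\ra W_m/H_m$ with the following properties.
\begin{enumerate}
\item Each point of $Y_m$ lying over a fixed point of $\mu_m$ in $E^4$ is fixed by $\mu_m$.
\item The map $Y_m\ra E^4$ induces an isomorphism of fundamental groups.
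\item Let $F_m\ra Y_m$ be the \'etale covering of degree $m$ defined by $\theta$. It induces an isomorphism in cohomology with coefficients in any field of characteristic different from $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbb K$ be an algebraically closed field of characteristic $\neq m$. View $\theta^j$, for $0<j<m$, as a rank one local system of $\mathbb K$-vector spaces. Call a variety $V$ mapping to $E^4$ {\em acyclic} if $H^*(V,\theta^j)=0$ for all these $j$. Property (3) says that $Y_m$ is acyclic, for each $\mathbb K$.

Since $H^*(E,\theta_0^j)=0$, each translate of a coordinate subtorus of positive dimension in $E^4$ is acyclic. If an $m$-group $H$ acts on $V$ over $E^4$, then $H^*(V/H,\theta^j)=H^*(V,\theta^j)^H$. So by the K\"unneth formula $H^*(W_m/H_m,\theta^j)$ is a direct sum of tensor products of four eigenspaces, indexed by the characters which are trivial on $H_m$. By lemma \ref{code} each summand has a factor $H^*(E,\theta_0^j)$. Hence $W_m/H_m$ is acyclic.

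We now modify the pair $(V,H)=(W_m,H_m)$ by two operations.
\begin{itemize}
\item We blow up a smooth $H$-invariant centre $S$ such that $S/H$ is acyclic. This adds to $H^*(V,\theta^j)$, equivariantly, shifted copies of the cohomology of the components of $S$. So $V/H$ remains acyclic.
\item If $g\in H$ has order $m$ and its fixed locus is a divisor, we replace $(V,H)$ by $(V/\langle g\rangle,H/\langle g\rangle)$. Then $V$ remains smooth and $V/H$ does not change.
\end{itemize}
Observe that, if $g$ acts by a scalar on the normal bundle of each component of its fixed locus, then the second operation applies after blowing up this locus. We shall reach the trivial group, and $Y_m$ will be the resulting variety.

In $W_m$ every component of a fixed locus is a product of curves and of ramification points. It is therefore enough to calculate in local coordinates $(x,y,z,u)$ at a point whose four components are ramification points.

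\smallskip\noindent
{\em The case $m=3$.} The fixed locus $x=y=z=0$ of $h$ consists of copies of the fourth curve. On each of them $t$ generates the covering group, so their quotients by $H$ are translates of a coordinate curve. We blow them up and divide by $h$.

On the quotient we have the chart $(y/x,z/x,x^3,u)$ and two similar ones. In each of them $t$ fixes the third coordinate, and has eigenvalues $\om,\om,\om^2$ on the other three. The fixed locus of $t$ is thus a disjoint union of curves $C_3/\mu_3=E$, each mapping isomorphically onto a translate of a coordinate curve. We blow them up.

Over each such curve the new fixed locus consists of a $\PP^1$-bundle, with normal eigenvalues $(\om,\om)$, and of a disjoint section, with normal eigenvalues $(\om^2,\om^2,\om^2)$. Both are acyclic. We blow them up and divide by $t$.

\smallskip\noindent
{\em The case $m=2$.} The fixed locus $y=z=0$ of $h^2$ consists of copies of $C_2\times C_2$. On each of them $H$ acts through the whole group $\mu_2\times\mu_2$, with acyclic quotient $E\times E$. We blow them up and divide by $h^2$.

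In the charts $(x,y/z,z^2,u)$ and $(x,z/y,y^2,u)$ the involution induced by $h$ is $(-1,1,-1,1)$. Its fixed locus consists of surfaces $\PP^1\times C_2$, where $C_2$ is the fourth curve. The group $H$ acts trivially on the cohomology of $\PP^1$, and through $\mu_2$ on $C_2$. So the quotients are acyclic. We blow up these surfaces and divide by $h$.

We get the charts $(x/z^2,y/z,z^4,u)$, $(z^2/x,y/z,x^2,u)$, and those obtained by exchanging $y$ and $z$. In all four, $t$ acts as $(-1,-1,1,-1)$. Its fixed locus is a disjoint union of curves $C_4/\mu_4$ and $C_2/\mu_2$, each mapping isomorphically onto a translate of a coordinate curve. We blow them up and divide by $t$.

\smallskip
This proves (3). All the centres are $\mu_m$-invariant and lie over the branch locus of $W_m\ra E^4$, whence the equivariance and (1).

For (2), write $W_m=\prod C_{n_i}$. Let $\Pi_i$ be the group of liftings of $\mu_{n_i}$ to the universal covering of $C_{n_i}$, and let $K_i$ be the kernel of $\Pi_i\ra\pi_1(E)$. Let $\Pi\subset\prod\Pi_i$ be the inverse image of $H_m$, and let $N\subset \Pi$ be generated by the elements with a fixed point. Since $K_i$ surjects onto $\mu_{n_i}$, the group $\Pi$ surjects onto $\pi_1(E^4)$. By (A) we must show that the inclusion $N\subset\Pi\cap\prod K_i$ is an equality.

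Each element of $H_m$ has a fixed point, so $N$ surjects onto $H_m$. For each $i$ there is an element of $H_m$ whose $i$-th entry $\xi$ generates $\mu_{n_i}$. If $\gamma,\gamma'\in\Pi_i$ are elliptic elements lying over $\xi$, then $\gamma^{-1}\gamma'$, placed in the $i$-th factor, is a quotient of two elements of $\Pi$ having fixed points. So it lies in $N$. The elliptic elements over $\xi$ have order $n_i$, are permuted by conjugation, and generate $K_i$. Therefore the elements $\gamma^{-1}\gamma'$ generate the kernel of $K_i\ra\mu_{n_i}$. Thus $N$ contains the product of these four kernels, and the equality follows.
\end{proof}

\section{Twisted coverings and their volumes}

Let $B:=E\times E$ and $Y:=Y_2\times Y_3$. The group $\Ga:=\mu_6=\mu_2\times\mu_3$ acts on $B$ by scalars. We let it act on $Y$ so that $\mu_m$ acts only on the factor $Y_m$. Set $\bar B:=B/\Ga$, and let $\Sigma\subset B$ be the set of points with nontrivial stabilizer. It consists of $6$-torsion points.

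Let $\Theta:=\{0\}\times E$. The bundle $\hol_B(\Theta)$ has a natural $\Ga$-linearization, and $\hol_B(6\Theta)$ is the pull back of $\hol(1)$ from $E/\mu_6\cong \PP^1$. Let $A$ be the pull back to $B$ of a very ample line bundle on $\bar B$, and define the ample linearized line bundles
$$L_2:=\hol_B(3\Theta)\otimes A,\qquad L_3:=\hol_B(2\Theta)\otimes A.$$

\begin{oss}\label{weights}
Let $b\in B$ be fixed by $\mu_m$. Then $\mu_m$ acts on the fibre of $L_m$ at $b$ trivially if $b\notin\Theta$, and faithfully if $b\in\Theta$. Both cases occur. It acts trivially on the fibre of the other bundle $L_{5-m}$.
\end{oss}

For $k\geq 0$ consider the automorphism
$$\varphi_k\colon B\ra B,\qquad \varphi_k(b_1,b_2):=(b_1+6kb_2,\,b_2).$$
It commutes with $\Ga$ and fixes $\Sigma$ pointwise.

The bundle $L_m^{\otimes m}$ is the pull back of a very ample bundle on $\bar B$. By Bertini's theorem it has an invariant section $s_m$ whose divisor $\Delta_m$ is smooth and disjoint from $\Sigma$. We first fix $s_2$ and then take $s_3$ very general, so that $\Delta_3$ is transversal to all the curves $\varphi_k^*\Delta_2$.

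Let $T_m$ be the flat line bundle on $E^4$ attached to the character $\theta$ of section \ref{fourfolds}. It is the quotient of $\C^4\times\C$ by the action $\la\cdot(z,v)=(z+\la,\theta(\la)v)$ of $\Z[\om]^4$. We linearize it by $\zeta\cdot(z,v)=(\zeta z,v)$, and we denote its pull back to $Y_m$ by the same symbol. Then $T_m^{\otimes m}$ is equivariantly trivial, and $F_m$ is given in $T_m$ by the equation $v^m=1$.

\begin{df}
Let $P_k\ra Y\times B$ be the covering defined, in the total space of $(T_2\boxtimes\varphi_k^*L_2)\oplus(T_3\boxtimes L_3)$, by
$$v_2^2=\varphi_k^*s_2,\qquad v_3^3=s_3.$$
\end{df}

The variety $P_k$ is smooth and projective, of dimension $10$. The group $\Ga$ acts on it, commuting with the covering group $\Z/2\times\Z/3$, and the action is free over $B\setminus\Sigma$.

\begin{lem}\label{local}
Over a sufficiently small invariant neighbourhood $D$ of $\Sigma$, the coverings $P_k$ and $P_0$ of $Y\times D$ are $\Ga$-equivariantly isomorphic.
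\end{lem}

\begin{proof}
Let $D$ be an invariant union of disjoint balls centred at the points of $\Sigma$, not meeting $\Delta_2\cup\varphi_k^*\Delta_2$. At $b\in\Sigma$ the bundles $\varphi_k^*L_2$ and $L_2$ have the same fibre. The identity of these fibres extends uniquely to an isomorphism over $D$ whose square carries $\varphi_k^*s_2$ to $s_2$. By uniqueness it is equivariant.
\end{proof}

By Hironaka's theorem there is an ideal sheaf on $P_0/\Ga$, trivial outside the fibres over $\Sigma/\Ga$, whose blow up is smooth. By lemma \ref{local} it determines a coherent ideal sheaf on each $P_k/\Ga$, which is algebraic by GAGA.

\begin{df}
The smooth projective variety $X_k$ is the blow up of $P_k/\Ga$ along this ideal. We denote by $q_k\colon X_k\ra\bar B$ the projection.
\end{df}

\begin{prop}\label{volume}
The varieties $X_k$ are of general type, and there is a constant $c>0$ such that
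$$\vol(X_k)=c\,(\varphi_k^*L_2+2L_3)^2\geq 864\,c\,k^2.$$
\end{prop}

\begin{proof}
Set $W:=W_2\times W_3$. The equations of $P_k$ define also a smooth covering $P_k'\ra W\times B$ of degree $6$. The group $G:=H_2\times H_3\times\Ga$ acts on it, and $X_k$ is birational to $P'_k/G$.

Since the bundles $T_m$ are flat, the equivariant projection $P'_k\ra W$ is a fibre bundle. So the eigenvalues at a fixed point of $P'_k$ include those at its image in $W$. By lemma \ref{code}, all nontrivial elements of $G$ have age $\geq 1$.

By Hurwitz' formula, $K_{P'_k}$ is numerically the pull back of the ample class $K_W+\varphi_k^*L_2+2L_3$. Hence (B) gives
$$\vol(X_k)=\frac{6}{|G|}\binom{10}{2}K_W^8\cdot(\varphi_k^*L_2+2L_3)^2.$$
Finally, $\Theta$ and $A$ are nef and $\varphi_k^*\Theta\cdot\Theta=36k^2$. Therefore
$$(\varphi_k^*L_2+2L_3)^2\geq 4\,\varphi_k^*L_2\cdot L_3\geq 24\cdot 36k^2.\qedhere$$
\end{proof}

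\section{The fundamental group}

\begin{prop}\label{simply}
The varieties $X_k$ are simply connected.
\end{prop}

\begin{proof}
The fibre of the bundle $P_k\ra Y$ is obtained from $B$ by two successive cyclic coverings, each totally branched along a smooth ample curve. Such a covering of a surface induces an isomorphism of fundamental groups (\cite{cornalba}). By the homotopy sequence of the bundle and by proposition \ref{Y}, the map $P_k\ra E^4\times E^4\times B$ identifies $\pi_1(P_k)$ with the lattice
$$\La=\La_2\oplus\La_3\oplus\La_B\subset\C^{10}$$
of this abelian variety. The universal covering of $P_k$ is thus its fibre product with $\C^{10}$. On it acts the group $\La\rtimes\Ga$, with quotient $P_k/\Ga$. Let $N$ be the normal subgroup generated by the elements with a fixed point. By (A) it suffices to show that $N=\La\rtimes\Ga$.

Fix $m$ and a generator $\zeta$ of $\mu_m$, and take $\la\in\La_m$, $\beta\in\La_B$. The element $(\la+\beta,\zeta)$ fixes the points of $\C^{10}$ whose components in the two corresponding factors are $z=\la/(1-\zeta)$ and $\beta/(1-\zeta)$. Let $b\in\Sigma$ be the image of the latter. By proposition \ref{Y}, $\zeta$ fixes all the points of $Y\times B$ lying over $([z],b)$.

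Since $(\zeta z,v)=(z-\la,v)$ is equivalent to $(z,\theta(\la)v)$, the element $\zeta$ acts on the fibre of $T_m$ by $\theta(\la)$. Let $\epsilon(b)$ be its eigenvalue on the fibre of $L_m$ at $b$. Pulling back by $\varphi_k$ does not change these eigenvalues. Then $\zeta$ multiplies $v_m$ by $\theta(\la)\epsilon(b)$, and by remark \ref{weights} it fixes the other coordinate $v_{5-m}$. We conclude that
\begin{equation}\label{fix}
(\la+\beta,\zeta)\in N\quad\text{whenever}\quad\theta(\la)\,\epsilon(b)=1.
\end{equation}
As $\beta$ varies, $b$ runs through all the fixed points of $\mu_m$ in $B$.

Taking commutators of one such element with $\La_B$, we get $(1-\zeta)\La_B\subset N$. This holds for both values of $m$, and $2$ and $1-\om$ generate the unit ideal of $\Z[\om]$. Hence $\La_B\subset N$.

Apply now (\ref{fix}) with $b\notin\Theta$, so that $\epsilon(b)=1$. It shows that $N$ contains $\zeta$ and the kernel of $\theta$, which has prime index in $\La_m$. Applying (\ref{fix}) with $b\in\Theta$, we find in $N$ an element of $\La_m$ outside this kernel. So $N$ contains $\mu_m$ and $\La_m$, for $m=2,3$.
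\end{proof}

\section{Cohomology rings and Pontryagin classes}

We shall map all the $X_k$ to one finite complex $Z$. To obtain it we divide by the covering group $\Z/2\times\Z/3$, but only away from the fibres over $\Sigma$.

For small $\varepsilon>0$ let $D_\varepsilon\subset B$ be the union of the open balls of radius $\varepsilon$ centred at the points of $\Sigma$. Consider the compact manifolds with boundary
$$M:=q_0^{-1}(\overline{D}_\varepsilon/\Ga),\qquad U:=\big(Y\times(B\setminus D_\varepsilon)\big)/\Ga .$$
The covering $P_0\ra Y\times B$ induces an unramified covering $\partial M\ra\partial U$ of degree $6$.

\begin{df}
Let $Z$ be the space obtained by attaching $M$ to $U$ along this covering, and let $q\colon Z\ra\bar B$ be the projection. Let $\mathcal V$ be the complex vector bundle on $Z$ obtained by glueing the tangent bundles of $M$ and $U$, through the differential of the covering.
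\end{df}

\begin{oss}\label{radius}
For $\varepsilon'<\varepsilon$ there is a natural map $Z_\varepsilon\ra Z_{\varepsilon'}$, given by the covering map over the shell $\overline D_\varepsilon\setminus D_{\varepsilon'}$ and by the identity elsewhere. Over the shell everything is a product with an interval, so this map is a homotopy equivalence. It is compatible with $q$ and with $\mathcal V$. We use these maps to identify the cohomology rings of all the $Z_\varepsilon$. Thus we are free to let $\varepsilon$ depend on $k$.
\end{oss}

Given $k$, take $\varepsilon$ so small that $\overline D_\varepsilon$ misses the branch curves and lemma \ref{local} applies to a neighbourhood of it. Then
$$X_k=M\cup U_k,$$
where $U_k\ra U$ is a branched covering with group $\Z/2\times\Z/3$. This covering and the identity of $M$ define a map
$$\pi_k\colon X_k\ra Z,\qquad q\circ\pi_k=q_k.$$

For a map $f$, write $H_*(f)$ for the reduced integral homology of its mapping cone. The next proposition is the place where we need two different primes.

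\begin{prop}\label{cone}
The group $H_*(\pi_k)$ is finite, and its order does not depend on $k$.
\end{prop}

\begin{proof}
The space $Z$ is obtained by attaching $X_k$ to $U$ along $U_k\ra U$. By excision, $H_*(\pi_k)=H_*(U_k\ra U)$. Consider the two factorizations
$$U_k\ra U_k^{(2)}\ra U,\qquad U_k\ra U^{(3)}\ra U,$$
where $U^{(2)}_k$ is the double covering $v_2^2=\varphi_k^*s_2$ and $U^{(3)}$ is the triple covering $v_3^3=s_3$.

\smallskip\noindent
{\bf Claim:} if $f$ is one of these four maps and $m$ is its degree, then $H_*(f)$ is a finite $m$-group.

\smallskip
Indeed, $f$ is a map of spaces which are proper over $(B\setminus D_\varepsilon)/\Ga$. Over a point of the corresponding branch curve, it is a homeomorphism of the fibres. Over any other point, it is the product of $F_m\ra Y_m$ with an identity map. By proposition \ref{Y}, it induces an isomorphism on the cohomology of every fibre, with coefficients in any field of characteristic $\neq m$. By proper base change and the Leray spectral sequence, the same holds for the total spaces. Since $H_*(f)$ is finitely generated, the claim follows.

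\smallskip
By the exact sequence of a composition, $H_*(\pi_k)$ is finite and
$$H_*(\pi_k)\cong H_*(U_k^{(2)}\ra U)\oplus H_*(U^{(3)}\ra U),$$
the summands being its $2$-primary and its $3$-primary part. They do not change if we replace $U$ by $U^\circ:=(Y\times(B\setminus\Sigma))/\Ga$, which only adds an open collar. The triple covering of $U^\circ$ does not involve $k$. The double covering is the pull back of the one for $k=0$ under the automorphism of $U^\circ$ induced by $\mathrm{id}\times\varphi_k$. So both summands are independent of $k$.
\end{proof}

In particular $\pi_k^*\colon H^*(Z,\Q)\ra H^*(X_k,\Q)$ is an isomorphism of rings.

\begin{prop}\label{pontryagin}
There is a class $\mathfrak p\in H^*(Z,\Q)$, independent of $k$, such that the total rational Pontryagin class of $X_k$ is $\pi_k^*\mathfrak p$.
\end{prop}

\begin{proof}
Let $X_k^\circ\subset X_k$ be the part lying over $B\setminus\Sigma$. Let $R_2,R_3\subset X_k^\circ$ be the compact divisors $v_2=0$ and $v_3=0$. Glue the tangent bundle of $X_k\setminus(R_2\cup R_3)$ to the pull back of the tangent bundle of $U^\circ$, through the differential of $X_k^\circ\ra U^\circ$. We obtain an algebraic vector bundle $\mathcal V_k$ on $X_k$, which is topologically $\pi_k^*\mathcal V$.

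The usual exact sequence for cyclic coverings gives
$$0\ra T_{X_k}\ra\mathcal V_k\ra\bigoplus_{m=2,3}\hol_{(m-1)R_m}(mR_m)\ra 0,$$
and $\hol_{(m-1)R_m}(mR_m)$ is the cokernel of $\hol(R_m)\ra\hol(mR_m)$. Writing $r_m$ for the class of $R_m$, we get
$$p(X_k)=\pi_k^*p(\mathcal V)\cdot\prod_{m=2,3}\frac{1+r_m^2}{1+m^2r_m^2}.$$

Now $m\,r_m=q_k^*\delta_m$, where $\delta_2,\delta_3\in H^2(\bar B,\Q)$ are the classes of the images of $\varphi_k^*\Delta_2$ and of $\Delta_3$. The class $\delta_3$ does not depend on $k$. The class $\delta_2$ does, but its square in $H^4(\bar B,\Q)\cong\Q$ does not, because $(\varphi_k^*\Delta_2)^2=\Delta_2^2$. Only the squares occur in the formula, and $q_k=q\circ\pi_k$, so we are done.
\end{proof}

\begin{oss}
The volume involves the mixed product $\delta_2\delta_3$, which is absent from the Pontryagin classes.
\end{oss}

\section{Finiteness of the diffeomorphism types}

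Recall the following result of Sullivan (\cite[Theorem 12.5]{sullivan}).

\begin{teo}\label{finite}
The integral cohomology ring, together with the rational Pontryagin classes, determines the diffeomorphism type of a simply connected compact K\"ahler manifold of complex dimension at least $3$ up to finitely many possibilities.
\end{teo}

\begin{proof}[Proof of theorem \ref{main}]
Let $d$ be the order of $H_*(\pi_k)$, and let $\mathcal L$ be the image of $H^*(Z,\Z)$ in $H^*(Z,\Q)$. By proposition \ref{cone} and the universal coefficient theorem, the kernel and the cokernel of
$$\pi_k^*\colon H^*(Z,\Z)\ra H^*(X_k,\Z)$$
have order dividing $d$.

This has two consequences. First, the torsion subgroup of $H^*(X_k,\Z)$ has bounded order. Second, identify $H^*(X_k,\Q)$ with $H^*(Z,\Q)$ through $\pi_k^*$. Then the image $\mathcal L_k$ of $H^*(X_k,\Z)$ satisfies $\mathcal L\subset\mathcal L_k\subset\frac1d\mathcal L$, so there are only finitely many possibilities for the graded ring $\mathcal L_k$.

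As a graded group, $H^*(X_k,\Z)$ is the direct sum of $\mathcal L_k$ and of its torsion subgroup. Its product is determined by that of $\mathcal L_k$ and by a bilinear map with values in the torsion subgroup, for which there are again finitely many choices. By proposition \ref{pontryagin} the Pontryagin class is always $\mathfrak p$. Hence the pairs $(H^*(X_k,\Z),p(X_k))$ fall into finitely many isomorphism classes.

By proposition \ref{simply} and theorem \ref{finite}, the $X_k$ belong to finitely many diffeomorphism types. One of these contains $X_k$ for infinitely many $k$, and $\vol(X_k)\ra\infty$ by proposition \ref{volume}.
\end{proof}

\begin{proof}[Proof of corollary \ref{alldim}]
Multiply the varieties of theorem \ref{main} by a product of $n-10$ fixed curves of genus $2$. They remain diffeomorphic, and all the volumes are multiplied by the same positive constant. The plurigenera of varieties of general type are constant in smooth projective families (\cite{siu}). So the volume is constant on each deformation class, and it takes finitely many values on a birationally bounded set.
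\end{proof}

Our construction needs two fourfolds and a surface, so it says nothing about the dimensions $4\leq n\leq 9$. Moreover the varieties $X_k$ are not minimal, since the resolutions in proposition \ref{Y} are not crepant. We do not know the answer to the following.

\begin{Question}
Can a closed differentiable manifold carry infinitely many deformation classes of projective structures with ample canonical divisor?
\end{Question}

\end{document}
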